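# Fully Dynamic k-Vertex Connectivity in Deterministic Subpolynomial Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain pairwise and global $k$-vertex connectivity of an $n$-vertex graph under edge insertions and deletions, for every $k\le(\log n)^{1/10}$. The algorithm is deterministic, and every update and query takes $n^{o(1)}$ worst-case time. To our knowledge, no algorithm with $o(n)$ time per operation was known in general graphs for any $k\ge3$, even with randomization and amortization. For $k=2$, the best worst-case bound was $\tilde O(\sqrt n)$.

## 1. Introduction

Let $G$ be a simple undirected graph on $n$ vertices that undergoes edge insertions and deletions. Write $\kappa(s,t)$ for the maximum number of internally vertex-disjoint $s$–$t$ paths, and $\kappa(G)$ for the vertex connectivity of $G$. The problem is to report these numbers up to a threshold $k$.

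### Previous results

The best bounds we know of for general graphs are as follows.

| Threshold | Update time | Source |
|---|---|---|
| $k=2$, amortized | $O(\log^2 n\,(\log\log n)^2)$ | [HNRS25], improving [HLT01] |
| $k=2$, worst case | $\tilde O(\sqrt n)$ | [Hen00] with sparsification; see [HNRS25] |
| $k=3$ | $O(n)$ | [EGIN97] |
| $k=4$ | $O(n\,\alpha(n))$ | [EGIN97] |
| constant $k\ge5$ | roughly linear in $n$ | sparsification [EGIN97] and a static algorithm |

Faster algorithms are known in restricted settings: offline updates with $k\le3$ [PSS19], planar graphs with $k\le3$ [EGIS98], and insertions only [CR26, AHKR26].

Much more is known for *edge* connectivity. Jin and Sun [JS21] and Jin, Sun and Thorup [JST24] obtained $n^{o(1)}$ worst-case time for every constant threshold. Meierhans, Probst Gutenberg and Yeh [MPY26] recently obtained randomized polylogarithmic worst-case time for thresholds 1 and 2.

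### Our result

**Theorem 1.** Let $1\le k\le(\log_2 n)^{1/10}$, and let $M\le n^2$ be an upper bound on $n$ plus the number of edges. There is a deterministic data structure, with preprocessing time and space $Mn^{o(1)}$, that performs each of the following operations in $n^{o(1)}$ worst-case time.

1. Insert or delete an edge.
2. Given $s\ne t$, return $\min(\kappa(s,t),k)$. If $s,t$ are nonadjacent and $\kappa(s,t)<k$, also return a minimum $s$–$t$ separator.
3. Return $\min(\kappa(G),k)$. If $\kappa(G)<k$, also return a minimum vertex cut.
4. Given a set $X$ of fewer than $k$ vertices and $s,t\notin X$, decide whether $s$ and $t$ are connected in $G-X$.

Some bound on $k$ is needed under the OMv conjecture, because operation 2 with unbounded $k$ solves dynamic bipartite matching [HKNS15].

### Approach and credit

Our scheme resembles the one that Schmidt, Schwentick and Todtenhoefer [SST23] use for regular tree languages. They cut a tree into *zones* arranged in a shallow hierarchy, store the behaviour of each zone at its boundary, and rebuild the hierarchy in background threads. We borrow the term *zone* for a sequential scheme on arbitrary graphs. The behaviour of a zone is now the cost of separating its boundary vertices.

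A zone of a tree has a boundary of constant size, whereas a zone of a general graph does not. Moreover, the degree reductions and contractions used for edge connectivity do not preserve vertex cuts. Two ingredients overcome this.

- Zones are well-connected sets of *edges* that share vertices. They can be repaired in time independent of the vertex degrees (Section 4).
- Each zone has a summary assembled from regions around its boundary vertices. Every region interacts with few others, so a repair changes little of the summary (Section 5).

Several tools are adapted from earlier work. Our zones are a vertex version of the boundary-linked clusters of [GRST21]. Their construction uses a cut-matching game [KRV09] with an entropy argument in the spirit of [KKOV07]. Their repair uses local flows, as in [OZ14, SW19]. Lemma 2 follows the splitting argument of [CDL+21]; static vertex sparsifiers of comparable size appear in [SY22]. Passing batches through a hierarchy of sparsifiers, and scheduling those batches, follows [NSW17, JS21].

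## 2. Conventions and cited results

From now on a *graph* is a finite set of edges, with loops and parallel edges allowed. The set of endpoints of an edge set $Y$ is $V(Y)$. We add a permanent loop at each input vertex.

For a vertex set $A$, let $N(A)$ be its neighbours outside $A$, let $N[A]=A\cup N(A)$, and let $E(A)$ be the set of edges with an endpoint in $A$. For $Y\subseteq P$, put
$$\partial_PY=V(Y)\cap V(P\setminus Y).$$
Note that $\partial_PE(A)\subseteq N(A)$. Sets and adjacency lists are stored in balanced search trees.

We assume that $n$ is sufficiently large, and set
$$\ell=\lceil\log_2n\rceil,\quad \gamma=2^{\lceil\ell^{1/2}\rceil},\quad \rho=2^{\lceil\ell^{3/5}\rceil},\quad W=2^{\lceil\ell^{4/5}\rceil},\quad \zeta=\lceil\ell^{1/10}\rceil .$$
All constants hidden by $O(\cdot)$ are absolute. We will use
$$2^{k^2}\le\rho^{O(1)},\qquad \gamma^{\zeta}\le\rho^{O(1)},\qquad \rho^{O(1)}\le\sqrt W,\qquad W^{O(k)}=n^{o(1)}.$$

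We use three published results. Both algorithms below are deterministic, and their inputs have size and capacities at most $n^{O(1)}$.

**Fact A** [BCK+23]. An integral maximum flow and a minimum cut in a directed network with $m$ arcs and integer capacities can be computed in time $mn^{o(1)}$.

**Fact B** [CGL+20]. Given a simple graph with $N$ vertices and $m$ edges, and $\delta\in[1/\gamma,1]$, one can partition its vertices in time $(N+m)n^{o(1)}$ so that:

- at most $\delta m$ edges join different parts;
- for every part $\Gamma$ and every $A\subseteq\Gamma$, at least $\gamma^{-O(1)}\min(|A|,|\Gamma\setminus A|)$ edges join $A$ to $\Gamma\setminus A$.

This is their expander decomposition, with conductance $\delta/(\log m)^{O(r^2)}$, for $r\approx\min(\ell^{1/5},\log m)$.

**Fact C** (important separators [Mar06, CLL09]). Let $v,z$ be distinct nonadjacent vertices. Among the connected sets $A$ with $v\in A$, $z\notin N[A]$ and $|N(A)|<k$, at most $4^k$ are inclusion-maximal.

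## 3. Mimicking small vertex cuts

A *cut* of a graph is a labelling $x$ of its vertices by $-,0,+$ that has fewer than $k$ zeros and no edge joining $-$ to $+$. Its *cost* $|x|$ is its number of zeros. It is *proper* if both signs occur.

Let $T\subseteq V(G)\cap V(H)$, and suppose that the vertices of $V(H)\setminus V(G)$ have fresh names. We say that $H$ *mimics $G$ on $T$* if the following hold.

- **(M1)** For every cut $x$ of $G$, some cut $y$ of $H$ agrees with $x$ on $T$ and has $|y|\le|x|$.
- **(M2)** For every cut $y$ of $H$, some cut $x$ of $G$ agrees with $y$ on $T$, has all its zeros among those of $y$, and uses every sign that $y$ uses.

Mimicking is transitive and passes to subsets of $T$. It also permits *gluing*: if $V(G)\cap V(G')\subseteq T$, then $H\cup G'$ mimics $G\cup G'$ on $T\cup V(G')$. To see this, apply (M1) or (M2) to the first part and keep the labels on $G'$.

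For a vertex set $A$, define a graph $\mathrm{Hub}(A)$. If $|A|<k$, it is the complete graph on $A$. Otherwise it consists of $k$ fresh vertices, each adjacent to all of $A$. Because a cut has fewer than $k$ zeros:

- **(H1)** In a cut of a graph containing $\mathrm{Hub}(A)$, the set $A$ does not carry both signs. Every sign on a fresh hub vertex also occurs on $A$.
- **(H2)** A labelling of $A$ that avoids one of the signs extends to the hub without additional zeros.

**Lemma 2.** Given a graph $C$ with $m$ edges and $T\subseteq V(C)$, one can compute in time $(2m)^{O(k)}$ a graph with at most $2^{O(k^2)}|T|$ edges that mimics $C$ on $T$.

*Proof.* Give the vertices of $T$ weight $k$ and all other vertices weight 1. We partition the edges into clusters, starting from the single cluster $C$. The boundary of a cluster $Y$ is
$$\mathrm{bd}\,Y=\partial_CY\cup(T\cap V(Y)),$$
and $w(Y)$ denotes its weight.

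Call $Y$ *splittable* if it has a cut in which each of the two signs has weight more than $j$ on $\mathrm{bd}\,Y$, where $j$ is the number of zeros outside $\mathrm{bd}\,Y$. In that case, split $Y$ into the set $Y_1$ of edges with a $+$ endpoint and the rest, $Y_2$. Then $Y_1$ has no $-$ vertex, $Y_2$ has no $+$ vertex, and they share only zeros. Therefore
$$w(Y_1),\,w(Y_2)<w(Y),\qquad w(Y_1)+w(Y_2)\le w(Y)+k^2 .$$
The boundaries of other clusters do not change.

Repeat until no cluster is splittable. There are fewer than $m$ splits. Splittability is tested by enumerating the zero set and solving a subset-sum problem on the remaining components. This gives the running time.

By the first inequality, a cluster of weight $w$ yields at most $2^w$ final clusters. If $w>k^2$, it yields at most $2^{k^2+1}(w-k^2)$, by induction on $w$:

- If both children have weight above $k^2$, use the second inequality.
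- If exactly one does, the count is at most $2^{k^2}+2^{k^2+1}(w-1-k^2)$.
- If neither does, the count is at most $2\cdot2^{k^2}$.

Initially $w=k|T|$, and each split adds at most $k^2$ to the total weight. So the final boundaries have total size $2^{O(k^2)}|T|$.

Output a loop at each boundary vertex, together with $\mathrm{Hub}(\mathrm{bd}\,Y)$ for each final cluster $Y$.

For (M2), each boundary avoids one sign by (H1). Give the other sign to all non-boundary vertices of that cluster.

For (M1), let $x$ be a cut of $C$, and suppose that some $\mathrm{bd}\,Y$ carries both signs. As $Y$ is not splittable, one sign, say $+$, has weight at most $j<k$ there. These $+$ vertices therefore lie outside $T$, and there are at most $j$ of them. Relabel them 0, and relabel all of $V(Y)\setminus\mathrm{bd}\,Y$ with $-$. The result is a cut of no greater cost, and no boundary has gained a sign. Repeat until no boundary carries both signs, and then apply (H2). ∎

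## 4. Zones

A *zone* is a graph $P$ with two kinds of edges: *ordinary edges*, of weight 1, and *pins*, which are loops of weight $W$. We write $\mu$ for weight. A vertex with at least one pin is a *terminal*, and $T(P)$ is the set of terminals. All zones will have weight at most $n^4$, as verified in Section 6.

A zone is *$\lambda$-linked* if
$$\min\bigl(\mu(Y),\mu(P\setminus Y)\bigr)\le\lambda\,|\partial_PY|\qquad\text{for all }Y\subseteq P .$$
In particular, a linked zone is connected.

For $Z\subseteq P$, let $\langle Z\rangle$ be $Z$ together with a new pin at every vertex of $\partial_PZ$. *Splitting $P$ along $Z$* replaces it by $\langle Z\rangle$ and $\langle P\setminus Z\rangle$. A terminal of $P$ is a terminal of each of these two zones that contains it.

**Lemma 3.** Let $P'\subseteq P$. Suppose that every bipartition of $P'$ has a side $Y$ with $\mu(Y)\le a|\partial_{P'}Y|$ and $|\partial_PY|\le c|\partial_{P'}Y|$. Then $\langle P'\rangle$ is $(a+(c+1)W)$-linked.

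*Proof.* Take a bipartition of $\langle P'\rangle$ with $b$ boundary vertices. Let $Y$ be the promised side of the induced bipartition of $P'$, so $|\partial_{P'}Y|\le b$.

Consider a new pin on the side of $Y$. If its vertex is in $V(Y)$, that vertex is in $\partial_PY$. Otherwise the vertex has an edge on the other side, so it is one of the $b$ boundary vertices. This side therefore weighs at most $ab+(cb+b)W$. ∎

Given functions $\sigma,\tau$ on $P$ and an integer $U$, define a network $\mathcal N(\sigma,\tau,U)$. It has a node for every edge $e$, and nodes $v_{\rm in},v_{\rm out}$ for every vertex $v$. Its arcs are:

- $v_{\rm in}\to v_{\rm out}$, of capacity $U$;
- $e\to v_{\rm in}$ and $v_{\rm out}\to e$, of infinite capacity, for each endpoint $v$ of $e$;
- source $\to e$, of capacity $\sigma(e)$, and $e\to$ sink, of capacity $\tau(e)$.

The cheapest network cut whose source side contains exactly the edge nodes $Y$ has capacity
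$$\sigma(P\setminus Y)+\tau(Y)+U|\partial_PY|. \tag{1}$$

### 4.1 Construction

**Lemma 4.** There is an integer $\lambda_0$ with $W\le\lambda_0\le W\gamma^{O(1)}$ such that any zone $P$ can be divided, by repeated splitting, into $\lambda_0$-linked zones of total weight at most $2\mu(P)$. This takes time $\mu(P)n^{o(1)}$.

*Proof.* Put $m=\mu(P)$, $U=16W\ell$ and $I=32\ell+1$. Place $\mu(e)$ tokens on each edge $e$. We build matchings $M_1,M_2,\dots$ on the $m$ tokens.

In round $i$, apply Fact B with $\delta=1/(8I^2)$ to the simple graph $M_1\cup\dots\cup M_{i-1}$. For $i\le I$, at most $m/(16I)$ pairs join different parts. If a part has more than $3m/4$ tokens, go to the final step below.

Otherwise, group the parts into two sides with at least $m/4$ tokens each. Let $\sigma(e)$ and $\tau(e)$ count the tokens of $e$ on the two sides, and compute a maximum flow in $\mathcal N(\sigma,\tau,U)$.

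- Suppose its value is below $m/8$. By (1), a minimum cut gives a set $Y$ with $\mu(Y),\mu(P\setminus Y)>m/8$ and $|\partial_PY|<m/(8U)$. Split along $Y$ and recurse on both zones.
- Otherwise, decompose the flow into unit paths, discarding cycles, in time $O(Um)$. This gives a matching $M_i$ of at least $m/8$ pairs across the two sides. Any $Y\subseteq P$ separates at most $U|\partial_PY|$ of these pairs, because their paths pass through $\partial_PY$.

*Fewer than $I$ matchings are produced.* Suppose that $I$ are produced. Choose a token uniformly at random, and let $b_i$ be its side in round $i$.

Each later round separates at most $m/(16I)$ pairs of $M_i$. So at least $m/16$ pairs of $M_i$ differ in $b_i$ but agree in all later bits. The token lies in such a pair with probability at least $1/8$. Given that pair, the later bits are determined and $b_i$ is uniform. Hence the conditional entropy satisfies $\mathsf H(b_i\mid b_{i+1},\dots,b_I)\ge1/8$. The chain rule gives $I/8\le\log_2m\le4\ell$, a contradiction.

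*Final step.* Let $\nu(e)$ count the tokens of $e$ in the large part, and put $\sigma=\mu-\nu$. Then $\sigma(P)<m/4$. The expansion of that part and the bound on separated pairs give
$$\min\bigl(\nu(Y),\nu(P\setminus Y)\bigr)\le\lambda_1|\partial_PY|\qquad\text{for all }Y\subseteq P, \tag{2}$$
for an integer $\lambda_1=IU\gamma^{O(1)}\ge U$.

Compute a set $Z$ minimizing (1) for the network $\mathcal N(\sigma,\nu,2\lambda_1)$. Comparison with the empty set gives $\nu(Z)+2\lambda_1|\partial_PZ|\le\sigma(Z)$. Thus $\mu(Z)\le m/2$ and $|\partial_PZ|\le m/(8U)$.

Let $P'=P\setminus Z$, and let $Y$ be the $\nu$-lighter side of a bipartition of $P'$. Put $b=|\partial_{P'}Y|$ and $c=|\partial_PY|$. Passing from $Z$ to $Z\cup Y$ removes the $c-b$ vertices of $\partial_PY\setminus\partial_{P'}Y$ from the boundary, and adds at most $b$ vertices. By the minimality of $Z$,
$$\sigma(Y)\le\nu(Y)+2\lambda_1(2b-c).$$
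By (2), $\nu(Y)\le\lambda_1c$, so $\sigma(Y)+\lambda_1c\le4\lambda_1b$. It follows that $\mu(Y)\le4\lambda_1b$ and $c\le4b$.

By Lemma 3, $\langle P'\rangle$ is $\lambda_0$-linked for $\lambda_0=4\lambda_1+5W$. Output it, and recurse on $\langle Z\rangle$ if $Z$ is nonempty.

*Accounting.* Every split has at most $m/(8U)$ boundary vertices, so it increases the weight by a factor of at most $1+1/(64\ell)$. Every recursive call receives weight at most $0.9m$, so the recursion depth is at most $28\ell$. The total weight therefore grows by a factor below 2. By Facts A and B, each depth takes time $\mu(P)n^{o(1)}$. ∎

### 4.2 Repair

**Lemma 5.** Let $P$ be $\lambda$-linked for an integer $\lambda$ with $W\le\lambda\le W^2$, and let $D\subseteq P$. In time $|D|n^{o(1)}$ one can find $Z$ with $D\subseteq Z\subseteq P$ such that
$$\mu(\langle Z\rangle)\le\gamma^{O(1)}\lambda|D|$$
and $\langle P\setminus Z\rangle$ is $\gamma^{O(1)}\lambda$-linked.

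*Proof.* Choose $r=O(\sqrt\ell)$ with $\gamma^r>2n^4$, so that $2^r=\gamma^{O(1)}$. Put $U=2^{r+1}\lambda$ and $h=2U\gamma$. For $Y\subseteq H\subseteq P$ and $B\subseteq V(H)$, define
$$\Phi_{H,B}(Y)=\partial_HY\cup(B\cap V(Y)).$$

**Claim.** Given $H$ and $B$, one can find in time $|B|n^{o(1)}$ sets $X\subseteq H$ and $B'\subseteq V(H')$, where $H'=H\setminus X$, such that
$$\mu(X)\le U|B|,\qquad|\partial_HX|\le2|B|,\qquad|B'|\le|B|/\gamma,$$
and
$$|\Phi_{H,B}(Y)|\le2|\Phi_{H',B'}(Y)|+\mu(Y)/U\qquad\text{for all }Y\subseteq H'. \tag{3}$$

*Proof of the claim.* Take the network $\mathcal N(0,\mu,U)$ of $H$, and add an infinite arc from the source to $v_{\rm in}$ for each $v\in B$. Run Dinic's blocking-flow algorithm until the residual distance from the source to the sink exceeds $3h+4$. The flow value is at most $U|B|$. Call an edge *full* if its sink arc is saturated. Full edges stay full, and their total weight is at most $U|B|$.

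This computation is local. A shortest augmenting path that reaches a non-full edge goes directly to the sink, so non-full edges send no flow to in-nodes. For each vertex encountered, keep a list of its full edges and a pointer to its first non-full edge.

Each breadth-first search stops at the first level containing an out-node with a non-full edge. Up to that level it scans only full edges. At that level, the blocking flow uses the pointers, which advance only past full edges. Thus each of the $O(h)$ phases takes $O(U|B|)$ steps, plus $O(h)$ steps per unit of flow. The total is $O(hU|B|)$ steps, whatever the degrees are.

Let $d$ be the final residual distance from the source. Every edge with $d(e)\le3h+3$ is full. Hence, for some $j\in\{1,\dots,h\}$, the set
$$F=\{e:3j<d(e)\le3j+3\}$$
has at most $U|B|/h$ edges. Put $X=\{e:d(e)\le3j\}$ and $B'=V(F)$. The bounds on $\mu(X)$ and $|B'|$ follow.

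Let $A=\bigl((B\cup V(X))\cap V(H')\bigr)\setminus B'$, and take $v\in A$. Then $d(v_{\rm in})\le3j+1$. The vertex $v$ has an edge in $H'$, and all such edges have distance above $3j+3$. Therefore $d(v_{\rm out})>3j+2$. These distances imply:

- the arc $v_{\rm in}\to v_{\rm out}$ is saturated;
- $v_{\rm out}$ sends no flow to $X$;
- $v_{\rm in}$ receives no flow from $H'$.

So $v$ sends exactly $U$ units to edges of $H'$ and receives none from them.

Now fix $Y\subseteq H'$ and put $J=\Phi_{H',B'}(Y)$. Consider the net flow that a vertex $v\in V(Y)$ sends into the edges of $Y$.

- If $v\in J$, it is at least $-U$.
- If $v\in A\setminus J$, it is exactly $U$, since all $H'$-edges of $v$ lie in $Y$.
- Otherwise it is 0, since $v\notin B$ and all $H$-edges of $v$ lie in $Y$.

The sum of these quantities is the flow from $Y$ to the sink. Therefore
$$U\,|(A\cap V(Y))\setminus J|-U|J|\le\min(\mu(Y),U|B|).$$
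Since $\Phi_{H,B}(Y)\subseteq J\cup(A\cap V(Y))$, this proves (3). Taking $Y=H'$ gives $|A|\le|B|+|B'|$. As $\partial_HX\subseteq A\cup B'$, we get $|\partial_HX|\le2|B|$. This proves the claim.

Start with $H=P\setminus D$ and $B=\partial_PD$. Apply the claim $r$ times, each time continuing with $(H',B')$. At the end $B$ is empty. Let $P'$ be the remaining graph and put $Z=P\setminus P'$.

The sizes of the successive sets $B$ sum to at most $4|D|$. This gives the running time, and also
$$\mu(Z)\le(W+4U)|D|,\qquad|\partial_PZ|\le10|D|.$$
The bound on $\mu(\langle Z\rangle)$ follows.

For $Y\subseteq P'$, the initial set $\Phi_{H,B}(Y)$ is $\partial_PY$, and the final one is $\partial_{P'}Y$. Iterating (3) gives
$$|\partial_PY|\le2^r|\partial_{P'}Y|+\mu(Y)/(2\lambda).$$
If $Y$ is the lighter side of a bipartition of $P'$, then $\mu(Y)\le\lambda|\partial_PY|$. Hence $|\partial_PY|\le2^{r+1}|\partial_{P'}Y|$ and $\mu(Y)\le2^{r+1}\lambda|\partial_{P'}Y|$. By Lemma 3, $\langle P'\rangle$ is $2^{r+3}\lambda$-linked. ∎

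Each zone will be repaired at most $\zeta+1$ times after its construction. All zones that we summarize will therefore be $\Lambda$-linked, for one fixed integer
$$\Lambda=\lambda_0\gamma^{O(\zeta)}=W\rho^{O(1)}\le W^2 .$$

## 5. A stable summary of a zone

Let $P$ be a $\Lambda$-linked zone with terminal set $T$. Put
$$q=k\Lambda,\qquad f=k4^k,\qquad g=3f\Lambda/W .$$
The important point is that $f$ and $g$ are $\rho^{O(1)}$, which is far smaller than $W$.

### 5.1 Regions

A nonempty vertex set $L$ is *local* if it is connected, $|N(L)|<k$ and $\mu(E(L))\le q$. The *region* $R(v)$ is the union of all local sets containing $v$; it may be empty. Note that $u\in R(v)$ if and only if $v\in R(u)$.

**Lemma 6.** For every vertex $v$, we have $|N(R(v))|\le f$ and $\mu(E(R(v)))\le3f\Lambda$. In particular, $R(v)$ contains at most $g$ terminals. The local sets containing $v$ can be listed in time $n^{o(1)}$.

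*Proof.* Let $A$ be the union of any nonempty family of local sets containing $v$. Add a vertex $z$ adjacent to all of $V(P)\setminus A$. Every member of the family is a set of the kind described in Fact C, and every set of that kind is contained in $A$. So $A$ is the union of the at most $4^k$ maximal ones, and $|N(A)|\le f$.

By linkedness, $\mu(E(A))$ is therefore at most $f\Lambda$ or at least $\mu(P)-f\Lambda$. If $\mu(P)\le3f\Lambda$, the weight bound is trivial. Otherwise, build $R(v)$ by adding one local set at a time. Each step adds weight at most $q\le f\Lambda$, so the weight cannot jump from the first range to the second. The bound on terminals follows because each has a pin of weight $W$.

To list the local sets, start with $L=\{v\}$ and $S=\emptyset$. Repeatedly choose a vertex of $N(L)\setminus S$ and branch on adding it to $L$ or to $S$. Report $L$ when $N(L)=S$. Abandon a branch when $|S|=k$ or $\mu(E(L))>q$; the latter test reads only $O(q)$ edges. A branch has at most $q+k$ steps, at most $k$ of which add to $S$. The time is $W^{O(k)}=n^{o(1)}$. ∎

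Two terminals $t,t'$ *interact* if $R(t')$ meets $N[R(t)]$. This relation is symmetric.

If they interact, some local set containing $t'$ meets $N[R(t)]$. Being connected, it either lies inside $R(t)$ or contains a vertex $u\in N(R(t))$. Accordingly, $t'\in R(t)$ or $t'\in R(u)$. By Lemma 6,
$$\text{each terminal interacts with at most }(f+1)g\text{ terminals}, \tag{4}$$
and these can be found in time $n^{o(1)}$.

### 5.2 The summary

Define
$$R=\bigcup_{t\in T}R(t),\qquad K=T\cup\bigcup_{t\in T}N(R(t)).$$
A vertex of $K\cap R(t)$ is a terminal, or lies in $N(R(t'))$ for some $t'$ interacting with $t$. Hence
$$|K\cap N[R(t)]|\le f+g+f(f+1)g=\rho^{O(1)}. \tag{5}$$

Order the terminals by name. The *cell* of $t$ is
$$C_t=E(R(t))\setminus\bigcup_{t'<t}E(R(t')).$$
The cells partition $E(R)$.

Every vertex $v\in V(C_t)\setminus K$ has all its edges in $C_t$. Indeed, since $v\notin K$, each set $E(R(t'))$ contains either all edges at $v$ or none of them.

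The *summary* $\Sigma(P)$ is the unweighted graph consisting of:

- a loop at each vertex of $K$;
- $\mathrm{Hub}(K\setminus R)$;
- for each terminal $t$, the graph from Lemma 2 that mimics $C_t$ on $K\cap V(C_t)$.

**Lemma 7.** The graph $\Sigma(P)$ mimics $P$ on $T$. It has at most $|T|\rho^{O(1)}$ edges and can be computed in time $\mu(P)n^{o(1)}$.

*Proof.* The size and time bounds follow from (5) and Lemmas 2 and 6.

Let $P_1$ consist of $E(R)$, the loops on $K$, and $\mathrm{Hub}(K\setminus R)$. Gluing one cell at a time shows that $\Sigma(P)$ mimics $P_1$ on $K$. It remains to show that $P_1$ mimics $P$ on $T$.

For (M1), take a cut of $P$ with sign classes $A_+$ and $A_-$. The edge sets $E(A_+)$ and $E(A_-)$ are disjoint. By symmetry, assume that the first is no heavier than the second. Its boundary consists of zeros, so linkedness gives $\mu(E(A_+))\le q$. Thus every component of $A_+$ is local.

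Relabel with $-$ those components that contain no terminal. The remaining $+$ vertices all lie in $R$. Restrict the cut to $R\cup K$ and extend it by (H2).

For (M2), take a cut of $P_1$. By (H1), $K\setminus R$ avoids one sign, say $+$. Label all of $V(P)\setminus(R\cup K)$ with $-$. The edges in $E(R)$ remain valid, and no other edge has a $+$ endpoint. No zero is added, and by (H1) no sign is lost. ∎

### 5.3 Stability

The next lemma bounds the change in the summary by the number of *pins* that are split off, rather than the number of edges.

**Lemma 8.** Suppose that $P$ and $P^\circ=\langle P\setminus Z\rangle$ are both $\Lambda$-linked, and let $p$ be the number of pins of $\langle Z\rangle$. Then $\Sigma(P)$ can be changed into $\Sigma(P^\circ)$ by $p\rho^{O(1)}$ edge insertions and deletions, in time $pn^{o(1)}$.

*Proof.* Call a terminal of $P$ or $P^\circ$ *dirty* if it is a terminal of $\langle Z\rangle$, or if it lies in $R(u)$ for some $u\in\partial_PZ$ in either zone. Call the other terminals *clean*. By Lemma 6, at most $p(1+2g)$ terminals are dirty. Every vertex that is a terminal of only one of the two zones is dirty.

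A connected set that contains a vertex of $P^\circ$ and avoids $\partial_PZ$ avoids all of $V(Z)$. Such a set has the same incident edges in both zones. Every local set containing a clean terminal is of this kind. So a clean terminal $t$ has the same $R(t)$, $N(R(t))$ and $E(R(t))$ in both zones.

The sets $C_t$ and $K\cap V(C_t)$ are determined by these data for $t$ and for the terminals interacting with $t$. They can change only if $t$ is dirty or interacts with a dirty terminal in one of the zones. By (4), this affects $p\rho^{O(1)}$ cells. We recompute their replacement graphs, each of size $\rho^{O(1)}$, and keep all the others.

Suppose that a vertex changes its membership in $K$ or in $K\setminus R$. Then it is dirty, or it lies in $K\cap N[R(t)]$ for a dirty terminal $t$ in one of the zones. By (5), there are $p\rho^{O(1)}$ such vertices. Each causes $O(k^2)$ changes to the loops and the hub.

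All affected objects can be found using Lemma 6. A vertex $v$ lies in $R$ exactly when $R(v)$ contains a terminal. To test membership in $K$, we maintain for each $v$ the number of terminals $t$ with $v\in N(R(t))$. ∎

### 5.4 Cuts hidden inside a zone

For the global query we also need
$$\beta(P)=\min\bigl(\{k\}\cup\{|N(L)|:\emptyset\ne L\subseteq V(P)\setminus T\}\bigr).$$

**Lemma 9.** The value $\beta(P)$, with a witness $N(L)$ when $\beta(P)<k$, can be computed in time $\mu(P)n^{o(1)}$. In the setting of Lemma 8, it can be updated in time $\mu(\langle Z\rangle)n^{o(1)}$.

*Proof.* It suffices to consider connected sets $L$.

*Local sets.* For every vertex, store a terminal-free local set containing it with the fewest neighbours, if one exists. Keep the neighbourhood sizes in a search tree. After the split, entries change only for vertices in $V(Z)$ or in an old region $R(u)$ with $u\in\partial_PZ$. We delete or recompute these entries.

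*Other sets.* Suppose that $L$ is connected and terminal-free, with $|N(L)|<k$ and $\mu(E(L))>q$. By linkedness, $\mu(P\setminus E(L))\le q$. In particular, $|T|\le q$.

Let $A$ be the union of the components of $P-N(L)$ that contain terminals. Then $\mu(E(A))\le q$, and each of these components is local, so $A\subseteq R$. The set $S=N(A)\cup(T\setminus A)$ is contained both in $N(L)$ and in $T\cup N[R]$. Also, $A\cup S$ is disjoint from $L$.

Therefore, whenever $|T|\le q$, we try every $S\subseteq T\cup N[R]$ with $|S|<k$. We explore the components of $P-S$ that contain terminals, and give up if their incident edges weigh more than $q$. If these components together with $S$ contain fewer than $|V(P)|$ vertices, we record $S$.

For a recorded $S$, the remaining vertices form a nonempty terminal-free set with neighbourhood inside $S$, so $\beta(P)\le|S|$. Conversely, each $L$ as above leads to a recorded set of size at most $|N(L)|$. This search takes time $W^{O(k)}=n^{o(1)}$, and we repeat it after each split. ∎

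## 6. The hierarchy

### 6.1 One layer

Let $G$ be a graph in which some vertices may be *marked*. A *layer* for $G$ is a family of $\Lambda$-linked zones such that:

- **(L1)** the ordinary edges of the zones partition $G$, and every zone has an ordinary edge;
- **(L2)** a vertex that is marked or lies in several zones is a terminal of every zone containing it.

Zones without ordinary edges are always discarded. Since zones are connected, each vertex of a remaining zone has an ordinary edge in that zone.

The layer stores $\Sigma(P)$ and $\beta(P)$ for each zone, and the minimum of the values $\beta(P)$. Its *output* is
$$G^+=\bigcup_P\Sigma(P).$$
Pins are loops and do not constrain cuts. So, by Lemma 7 and gluing, $G^+$ mimics $G$ on the set of all terminals, which includes the marked vertices.

A *batch* is a set of edge insertions, edge deletions, and markings of vertices of the resulting graph.

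**Lemma 10.** A layer can process up to $\zeta+1$ batches after its construction by Lemma 4. A batch of size $b$ takes time $bn^{o(1)}$ and changes at most $b\rho^{O(1)}$ edges of $G^+$.

*Proof.* Call a vertex *requested* if it is newly marked or is an endpoint of an inserted edge. For each zone $P$, let $D_P$ consist of its deleted edges and one edge at each requested non-terminal vertex of $P$. A non-terminal lies in only one zone, so $\sum_P|D_P|\le2b$.

For each nonempty $D_P$, apply Lemma 5 to obtain $Z_P$, and replace $P$ by $\langle P\setminus Z_P\rangle$. Thus a zone is repaired at most once per batch.

Form one zone $Q$ from all the zones $\langle Z_P\rangle$. Remove the deleted edges from $Q$, add the inserted edges, and add a pin at every requested vertex. Then divide $Q$ into linked zones by Lemma 4.

Splitting preserves (L2). A requested vertex is pinned in $Q$. If it also remains in an old zone $P$, then either it was already a terminal there, or it lies in $\partial_PZ_P$ and has received a pin. So (L1) and (L2) hold again.

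By Lemma 5, the zones $\langle Z_P\rangle$ have total weight $bW\rho^{O(1)}$. By Lemma 4, the same bound holds for the zones obtained from $Q$. Both families therefore contain only $b\rho^{O(1)}$ pins. Lemmas 7–9 now give the stated bounds. ∎

### 6.2 Towers

A *tower* for $G$ consists of graphs $G_0=G,G_1,\dots,G_d=\emptyset$ and, for each $i<d$, a layer for $G_i$ with output $G_{i+1}$. No vertices are marked except during queries.

To build a fresh layer for a graph with $m$ edges, regard the graph as one zone without pins and apply Lemma 4. This creates at most $m/W$ pins. By Lemma 7, the output has at most
$$m\rho^{O(1)}/W\le m/\sqrt W$$
edges. Hence $O(\ell^{1/5})$ fresh layers reach the empty graph, in total time $mn^{o(1)}$.

To apply a batch to a tower, pass it through the layers using Lemma 10. The changes to the output of one layer form the batch for the next. The top graph may become nonempty. In that case, build fresh layers on it until the top is empty again.

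**Lemma 11.** A tower for a graph with at most $M$ edges can be built in time $Mn^{o(1)}$. It can then process up to $\zeta+1$ batches, each of size $b\le n^3$, in time $bn^{o(1)}$ per batch.

*Proof.* Each batch adds $O(\ell^{1/5})$ layers, so $d=O(\zeta\ell^{1/5})=O(\ell^{3/10})$. On its way up, a batch grows by a factor of at most
$$\rho^{O(d)}=2^{O(\ell^{9/10})}=n^{o(1)}.$$
This bounds the work in the old layers. Since the top graph was empty, it also bounds the size of the graph on which fresh layers are built.

The weight created is at most $W$ times the time spent. By induction over the steps, every zone therefore has weight at most $n^{3+o(1)}\le n^4$, as assumed in Section 4. ∎

### 6.3 Queries

Consider a tower that has processed at most $\zeta$ batches. A query applies one more batch, which marks at most $k+1$ vertices in every layer. We add no fresh layers for this batch. The top graph $G_d$ then has $n^{o(1)}$ edges and mimics $G_0$ on the marked vertices. After answering, we undo the batch.

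**Pairwise connectivity.** Mark $s$ and $t$. If they are adjacent, also delete their edge in the query batch, and add one to the answer before capping it at $k$.

By Menger's theorem, we need the least cost of a cut with $x(s)=-$ and $x(t)=+$, or the information that no such cut exists. By (M1) and (M2), the answer is the same in $G_0$ and $G_d$. We compute it in $G_d$ by a maximum flow.

An optimal cut of $G_d$ lifts by (M2) to a cut of $G_0$ whose zero set is a subset of its own. By optimality, the two zero sets are equal. This gives the separator.

**Vertex failures.** Mark $X\cup\{s,t\}$. The set $X$ separates $s$ from $t$ exactly when there is a cut of cost $|X|$ that is zero on $X$, $-$ on $s$ and $+$ on $t$. Mimicking preserves this property, so a search in $G_d-X$ answers the query.

**Global connectivity.** Mark any $k$ vertices. Let $c(H)$ be the least cost of a proper cut of $H$, or $k$ if there is none. Then $c(G_0)=\min(\kappa(G),k)$. We claim that
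$$c(G_i)=\min\Bigl(c(G_{i+1}),\ \min_{P\text{ in layer }i}\beta(P)\Bigr). \tag{6}$$

For "$\le$", (M2) gives $c(G_i)\le c(G_{i+1})$. Next, let $L$ be a nonempty terminal-free set in a zone, with $|N(L)|<k$. It has the same neighbourhood in $G_i$, and it contains no marked vertex. So some marked vertex lies outside $N[L]$, and $N(L)$ is the zero set of a proper cut.

For "$\ge$", take an optimal proper cut of $G_i$, if there is one. If both signs occur on terminals, apply (M1). Otherwise, one sign class contains no terminal. By (L2), a component of that class lies in a single zone $P$. Its neighbours are zeros, so $\beta(P)\le c(G_i)$.

This proves (6). We compute $c(G_d)$ with any polynomial-time algorithm and combine it with the stored minima of the layers. As before, (M2) and optimality show that the best zero set found is a minimum vertex cut of $G$ itself.

Each query takes time $n^{o(1)}$.

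## 7. Worst-case updates

It remains to keep an up-to-date tower that has processed at most $\zeta$ batches. We do this with background threads.

Store towers persistently, by simulating their memory with a binary trie and path copying. This costs a factor $O(\log n)$. A computation can then start from any finished version of a tower without altering that version.

Put $a=\lceil M^{1/\zeta}\rceil=n^{o(1)}$ and $p_j=a^j$. Then $M\le p_\zeta\le2^\zeta M$. Measure time by the number of updates, and keep a log of the last $O(p_\zeta)$ updates.

There are threads $0,\dots,\zeta$. The preprocessed tower is the version of every thread for time 0. At each positive multiple $t$ of $p_j$, thread $j$ starts computing a version for the graph at time $t$. It spreads this work evenly over updates $t,\dots,t+p_j-1$.

- Thread $\zeta$ recovers the graph from its previous version and the log, and builds a tower from scratch. This takes time $p_\zeta n^{o(1)}$.
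- Thread $j<\zeta$ takes the latest finished version of thread $j+1$. That version is for a time $t'$ with $t-2p_{j+1}<t'\le t$. The thread applies the net effect of updates $t'+1,\dots,t$ as one batch. By Lemma 11, this takes time $p_{j+1}n^{o(1)}=p_jn^{o(1)}$.

Each of the $\zeta+1$ threads thus performs $n^{o(1)}$ work per update. A version of thread $j$ has processed at most $\zeta-j$ batches. Since $p_0=1$, thread 0 has a finished version of the current graph after every update. Queries use this version as in Section 6.3.

For the space bound, each job allocates its trie nodes in its own memory area, of size $Mn^{o(1)}$. The version of thread $j$ for time $t$ is used directly only by jobs that start before time $t+2p_j$. Following the chain of derived versions, nothing refers to its area after time
$$t+2(p_j+\dots+p_0)\le t+4p_j .$$
So each thread can reuse five areas cyclically, and the total space is $Mn^{o(1)}$.

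This completes the proof of Theorem 1. ∎

Two questions remain open: whether polylogarithmic time is possible for constant $k\ge3$, and whether the dependence on $k$ can be made polynomial.

## References

- [AHKR26] F. Adena, M. Henzinger, C. Kern, D. Rutschmann. Incremental exact vertex connectivity. arXiv:2610.21531.
- [BCK+23] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
- [CDL+21] P. Chalermsook, S. Das, B. Laekhanukit, Y. Kook, Y. P. Liu, R. Peng, M. Sellke, D. Vaz. Vertex sparsification for edge connectivity. SODA 2021.
- [CGL+20] J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020; arXiv:1910.08025.
- [CLL09] J. Chen, Y. Liu, S. Lu. An improved parameterized algorithm for the minimum node multiway cut problem. Algorithmica 55, 2009.
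- [CR26] N. I. Christiansen, E. Rotenberg. Deterministic incremental triconnectivity in $O(\log^2n)$ worst-case time. arXiv:2610.32721.
- [EGIN97] D. Eppstein, Z. Galil, G. F. Italiano, A. Nissenzweig. Sparsification—a technique for speeding up dynamic graph algorithms. J. ACM 44, 1997.
- [EGIS98] D. Eppstein, Z. Galil, G. F. Italiano, T. H. Spencer. Separator-based sparsification II: edge and vertex connectivity. SIAM J. Comput. 28, 1998.
- [GRST21] G. Goranci, H. Räcke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.
- [Hen00] M. Henzinger. Improved data structures for fully dynamic biconnectivity. SIAM J. Comput. 29, 2000.
- [HKNS15] M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
- [HLT01] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. J. ACM 48, 2001.
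- [HNRS25] J. Holm, W. Nadara, E. Rotenberg, M. Sokołowski. Fully dynamic biconnectivity in $\tilde O(\log^2n)$ time. STOC 2025; arXiv:2503.21733.
- [JS21] W. Jin, X. Sun. Fully dynamic s-t edge connectivity in subpolynomial time. FOCS 2021; arXiv:2004.07650.
- [JST24] W. Jin, X. Sun, M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024; arXiv:2401.09700.
- [KKOV07] R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.
- [KRV09] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. J. ACM 56, 2009.
- [Mar06] D. Marx. Parameterized graph separation problems. Theoret. Comput. Sci. 351, 2006.
- [MPY26] S. Meierhans, M. Probst Gutenberg, Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. FOCS 2026; arXiv:2610.00491.
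- [NSW17] D. Nanongkai, T. Saranurak, C. Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. FOCS 2017.
- [OZ14] L. Orecchia, Z. A. Zhu. Flow-based algorithms for local graph clustering. SODA 2014.
- [PSS19] R. Peng, B. Sandlund, D. D. Sleator. Optimal offline dynamic 2,3-edge/vertex connectivity. WADS 2019; arXiv:1708.03812.
- [SST23] J. Schmidt, T. Schwentick, J. Todtenhoefer. On the work of dynamic constant-time parallel algorithms for regular tree languages and context-free languages. MFCS 2023; arXiv:2307.10131.
- [SW19] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
- [SY22] T. Saranurak, S. Yingchareonthawornchai. Deterministic small vertex connectivity in almost linear time. FOCS 2022.
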